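\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cone}{\mathcal C}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Ginzburg--Landau saddle solutions]{Ginzburg--Landau saddle solutions and their sharp dimension of stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q56; 35B35; 35B08; 35B06; 35J47}
\keywords{Ginzburg--Landau equation; Saddle solutions; Stability; Complex cones}

\begin{abstract}
The complex Ginzburg--Landau equation in $\C^m=\R^{2m}$, $m\ge2$, has exactly one bounded solution with the same phase as $z_1^2+\dots+z_m^2$. We prove that this saddle solution is stable if and only if $2m\ge 8$, although its zero set is area minimizing in every dimension. In $\R^6$ its Morse index is infinite. The instability comes from Liouville theorems for symmetric stable solutions of general gradient systems in $\R^4$ and $\R^6$.
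\end{abstract}
\maketitle

\section{Introduction}
This paper deals with entire solutions of the Ginzburg--Landau equation
\begin{equation}\label{GL}
-\Delta u=(1-|u|^2)u,\qquad u:\R^{2m}\to\C,\quad m\ge2 .
\end{equation}
We write the points of $\R^{2m}=\C^m$ as $z=x+iy$ with $x,y\in\R^m$, and we set
\[
q(z)=z_1^2+\dots+z_m^2=|x|^2-|y|^2+2i\,x\cdot y,\qquad \cone=\{q=0\}.
\]
The cone $\cone$ is the counterpart in codimension two of the Simons cone $\{\re q=0\}$. For $m=2$ it consists of two orthogonal planes.

The Allen--Cahn equation has a saddle solution with the sign of $\re q$, and its stability is by now understood. Cabr\'e and Terra \cite{CT1,CT2} showed that it is unstable in dimensions $4$ and $6$. It is stable for $2m\ge14$ by Cabr\'e \cite{C}, and for $2m=8,10,12$ by Liu, Wang and Wei \cite{LWW}. These are the dimensions in which the Simons cone minimizes area.

Since $\cone$ is a complex variety, it minimizes area for every $m$. On the same grounds Liu, Ma, Wei and Wu \cite{LMWW} conjectured that their saddle solution of the magnetic Ginzburg--Landau equations in $\R^4$ is a minimizer; for stable solutions of the magnetic equations in $\R^4$ see \cite{LWY,B}. For \eqref{GL}, the stability of the radial vortices in the plane was studied in \cite{M,DFK}, and a saddle solution in $\R^3$ was found in \cite{CP}. The work closest to ours is the preprint \cite{G} on global minimizers in dimensions four and eight. In $\R^8$ it constructs both a global minimizer and an entire solution with a prescribed zero set.

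Our aim is to find all the dimensions in which the solution of \eqref{GL} attached to $\cone$ is stable. To our knowledge this question was open. The answer differs from the one that the area functional predicts.

Part of the argument applies to any gradient system
\begin{equation}\label{system}
\Delta u=DW(u),\qquad u:\R^{2m}\to\R^k,\qquad W\in C^\infty(\R^k),\quad W\ge0,
\end{equation}
of which \eqref{GL} is the case $W(u)=\frac14(1-|u|^2)^2$. Solutions are always classical, hence smooth. We write $B_R=\{|z|<R\}$ and
\[
e(u)=\tfrac12|\nabla u|^2+W(u),\qquad
Q(\phi)=\int_{\R^{2m}}|\nabla\phi|^2+D^2W(u)[\phi,\phi]\,dz .
\]
A solution is \emph{stable} in an open set if $Q(\phi)\ge0$ for every smooth $\phi$ with compact support in that set, and simply stable if the set is $\R^{2m}$. No symmetry is imposed on $\phi$. A \emph{saddle solution} is a bounded solution of \eqref{GL} such that $u\bar q$ is real and positive outside $\cone$. A function $u$ is \emph{invariant} if
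\[
u(Ax,Ay)=u(x,y)\qquad\text{for all }A\in SO(m).
\]

The main result is the following.

\begin{theorem}\label{main}
For every $m\ge2$ there is exactly one saddle solution $u$. It is invariant and it vanishes precisely on $\cone$. Moreover:
\begin{enumerate}[\rm(i)]
\item if $2m=4$, then $u$ is unstable;
\item if $2m=6$, then $u$ is unstable outside every ball, so its Morse index is infinite;
\item if $2m\ge8$, then $u$ is stable.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) follow from two Liouville theorems, which need no sign or phase condition.

\begin{theorem}\label{four}
Let $m=2$ and let $u$ be a bounded, invariant, stable solution of \eqref{system} with $\int_{B_R}W(u)=o(R^4)$ as $R\to\infty$. Then $u$ is constant.
\end{theorem}

\begin{theorem}\label{six}
Let $m=3$ and let $u$ be an invariant solution of \eqref{system} with $\int_{B_R}e(u)\le CR^4\log R$ for $R\ge2$. If $u$ is stable, then it is constant. If $u$ is stable outside a ball, then $\int_{\R^6}W(u)|z|^{-4}\,dz<\infty$.
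\end{theorem}

In Theorem \ref{four} the symmetry group is a single circle. The growth allowed in Theorem \ref{six} is that of a flat vortex. Theorem \ref{main} shows that the saddle solution does not minimize the energy in dimensions $4$ and $6$. We do not decide whether it does for $2m\ge8$.

The proofs start from a quadratic change of variables, under which invariant functions on $\R^{2m}$ become functions on $\R^{m+1}$ and the Laplacian is preserved up to a factor. For $m=2$ this is the Hopf, or Kustaanheimo--Stiefel, map \cite{KS}. For functions of $|x|$ and $|y|$ alone it is the reduction of Ruf and Srikanth \cite{RS} and Pacella and Srikanth \cite{PS}; see also \cite{MP}, where it is carried out in a ball. We need it for functions that depend on $x\cdot y$ as well. The translations of $\R^{m+1}$ are not symmetries of the equation, and they supply the directions of instability.

To prove stability we restrict an arbitrary perturbation to the complexified two-planes of $\R^m$ and expand it in a Fourier series. A commutator estimate on $SO(m)$ bounds the modes from below by an elementary form or by the form that governs the translations just mentioned. We show that the latter is nonnegative by combining a Pohozaev identity, a Hardy inequality and three first order monotonicity properties.

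The paper is arranged as follows. Section \ref{sec:red} contains the change of variables, and Section \ref{sec:low} the proofs of Theorems \ref{four} and \ref{six}. In Section \ref{sec:saddle} we construct the saddle solution and establish its monotonicity. Section \ref{sec:stab} completes the proof of Theorem \ref{main}.

\section{A reduction for invariant functions}\label{sec:red}
We set
\[
\xi_1=\re q,\quad \xi_2=\operatorname{Im}q,\quad s=|q|,\quad
\tau=2\sqrt{|x|^2|y|^2-(x\cdot y)^2},\quad \rho=|z|^2 ,
\]
so that $\rho^2=\xi_1^2+\xi_2^2+\tau^2=s^2+\tau^2$. The operator
\[
\Lambda=\partial_{\xi_1}^2+\partial_{\xi_2}^2+\partial_\tau^2+\frac{m-2}{\tau}\,\partial_\tau
\]
is the Laplacian of $\R^2\times\R^{m-1}$ on functions that are radial in the second factor.

\begin{lemma}\label{reduction}
In $\{\tau>0\}$ the gradients of $\xi_1,\xi_2,\tau$ are mutually orthogonal and have squared length $4\rho$. Locally in this set, a smooth invariant function $u$ is a smooth function $v$ of $(\xi_1,\xi_2,\tau)$, and
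\begin{equation}\label{laplacian}
|\nabla u|^2=4\rho\,|\nabla v|^2,\qquad \Delta u=4\rho\,\Lambda v .
\end{equation}
There is $c_m>0$ such that, for every measurable $v\ge0$,
\begin{equation}\label{measure}
\int_{\R^{2m}}v(\xi_1,\xi_2,\tau)\,dz=c_m\int_{\R^2\times(0,\infty)}v\,\frac{\tau^{m-2}}{\rho}\,d\xi\,d\tau .
\end{equation}
\end{lemma}

\begin{proof}
One has $\nabla\xi_i\cdot\nabla\xi_j=4\rho\delta_{ij}$, $\nabla\rho\cdot\nabla\xi_i=4\xi_i$, $|\nabla\rho|^2=4\rho$, $\Delta\xi_i=0$ and $\Delta\rho=4m$. From $\tau\nabla\tau=\rho\nabla\rho-\xi_1\nabla\xi_1-\xi_2\nabla\xi_2$ we obtain
\[
\nabla\tau\cdot\nabla\xi_i=0,\qquad|\nabla\tau|^2=4\rho,\qquad\tau\Delta\tau=4(m-2)\rho .
\]
Thus $(\xi_1,\xi_2,\tau)$ is a submersion. It determines the Gram matrix of $(x,y)$, so the components of its fibres are the orbits of $SO(m)$. This gives $v$, and \eqref{laplacian} is the chain rule.

For \eqref{measure}, let $a=|x|$, let $b$ be the component of $y$ along $x$, and let $c$ be the length of its component orthogonal to $x$. The image of $dz$ is a constant times $a^{m-1}c^{m-2}\,da\,db\,dc$. The map $(a,b,c)\mapsto(\xi_1,\xi_2,\tau)=(a^2-b^2-c^2,2ab,2ac)$ has Jacobian $8a\rho$, and \eqref{measure} follows.
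\end{proof}

Next we express the derivatives of $v$ in a way that is regular across $\{\tau=0\}$. Let $\Pi_1,\dots,\Pi_M$ be the harmonic polynomials
\[
\xi_1,\qquad\xi_2,\qquad 2(x_iy_l-x_ly_i)\quad(1\le i<l\le m).
\]
Then $\sum_j\Pi_j^2=\rho^2$. For $z\ne0$ we define
\[
D_ju=\frac{\nabla\Pi_j\cdot\nabla u}{2\rho}.
\]

\begin{lemma}\label{commutation}
If $u$ is smooth and invariant, then in $\R^{2m}\setminus\{0\}$
\begin{gather*}
\sum_j|D_ju|^2=\frac{|\nabla u|^2}{|z|^2},\qquad
\sum_j\Pi_jD_ju=z\cdot\nabla u,\\
\Delta D_ju=D_j\Delta u-\frac{2\Pi_j}{|z|^4}\,\Delta u .
\end{gather*}
\end{lemma}

\begin{proof}
By continuity we may work in $\{\tau>0\}$. For $j\ge3$ write $\Pi_j=\tau\omega_j$, so that $\sum_{j\ge3}\omega_j^2=1$. A direct computation gives $\nabla\Pi_j\cdot\nabla\xi_i=0$, and $\omega_j$ is homogeneous of degree zero. Hence $\nabla\omega_j$ is orthogonal to $\nabla\xi_1,\nabla\xi_2,\nabla\rho$, and so also to $\nabla\tau$. Since $\Delta\Pi_j=0$, we get $\Delta\omega_j=-4(m-2)\rho\,\omega_j/\tau^2$. Moreover
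\[
D_1u=2v_{\xi_1},\qquad D_2u=2v_{\xi_2},\qquad D_ju=2\omega_jv_\tau\quad(j\ge3).
\]
This proves the first identity. The second follows from $\sum_j\Pi_j\nabla\Pi_j=\rho\nabla\rho$. Finally
\begin{gather*}
\end{gather*}
\vspace{-2\baselineskip}
\[
\Delta(v_{\xi_i})=4\rho\,\partial_{\xi_i}\Lambda v,\qquad
\Delta(\omega_jv_\tau)=4\rho\,\omega_j\Big(\Lambda v_\tau-\frac{m-2}{\tau^2}v_\tau\Big)=4\rho\,\omega_j\,\partial_\tau\Lambda v .
\]
That is, $\Delta D_ju=\rho D_j(\rho^{-1}\Delta u)$ for every $j$, and $D_j\rho=2\Pi_j/\rho$.
\end{proof}

\section{Dimensions four and six and proofs of Theorems \ref{four} and \ref{six}}\label{sec:low}
In this section $u$ is an invariant solution of \eqref{system} and $\phi_j=D_ju$. By Lemma \ref{commutation},
\begin{equation}\label{jacobi}
-\Delta\phi_j+D^2W(u)\phi_j=\frac{2\Pi_j}{|z|^4}\,DW(u)\qquad\text{in }\R^{2m}\setminus\{0\}.
\end{equation}
Invariance forces $\nabla u(0)=0$, so $|\phi_j|\le C$ and $|\nabla\phi_j|\le C/|z|$ near the origin. Thus $\phi_j\in H^1_{\rm loc}$. By density, $\eta\phi_j$ is admissible in the stability inequality whenever $\eta$ is Lipschitz with compact support.

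\begin{lemma}\label{trace}
For $m=2,3$ and every such $\eta$,
\[
\sum_jQ(\eta\phi_j)=\int\frac{|\nabla\eta|^2|\nabla u|^2}{|z|^2}-4\int W(u)\,\eta\,\frac{z\cdot\nabla\eta}{|z|^4}-G_m(\eta),
\]
where $G_2(\eta)=4\pi^2\eta(0)^2W(u(0))$ and $G_3(\eta)=4\int\eta^2W(u)|z|^{-4}$.
\end{lemma}

\begin{proof}
Multiply \eqref{jacobi} by $\eta^2\phi_j$ and integrate over $\{|z|>\epsilon\}$. The boundary term is $O(\epsilon^{2m-2})$. Letting $\epsilon\to0$, summing over $j$ and using Lemma \ref{commutation}, we find
\[
\sum_jQ(\eta\phi_j)=\int\frac{|\nabla\eta|^2|\nabla u|^2}{|z|^2}+2\int\eta^2\,\frac{z}{|z|^4}\cdot\nabla\big(W(u)\big).
\]
Now integrate by parts. The divergence of $z/|z|^4$ is $2\pi^2\delta_0$ in $\R^4$ and $2|z|^{-4}$ in $\R^6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Since $u$ is bounded, so is $\nabla u$. Let $\eta_R=\min\{1,(2-\log|z|/\log R)^+\}$. The first integral in Lemma \ref{trace} is $O(1/\log R)$. The second one is at most
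\[
\frac{1}{\log R}\int_{R<|z|<R^2}\frac{W(u)}{|z|^4}
\]
in absolute value. This tends to zero, because each of the $O(\log R)$ dyadic annuli contributes $o(1)$ to the integral. Hence
\[
\lim_{R\to\infty}\sum_jQ(\eta_R\phi_j)=-4\pi^2W(u(0))\le0 .
\]
By stability $Q(\eta_R\phi_j)\to0$ for each $j$. The Cauchy--Schwarz inequality for the nonnegative form $Q$ then gives $Q(\eta_R\phi_j,\psi)\to0$ for every $\psi\in C_c^\infty(\R^4\setminus\{0\})$. So the left-hand side of \eqref{jacobi} vanishes for all $j$. It follows that $DW(u)\equiv0$, and the bounded harmonic function $u$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{six}]
We have $4|\eta||\nabla\eta||z|^{-3}\le2\eta^2|z|^{-4}+2|\nabla\eta|^2|z|^{-2}$. So, if $u$ is stable in an open set containing the support of $\eta$, Lemma \ref{trace} yields
\begin{equation}\label{six-ineq}
\int\frac{\eta^2\,W(u)}{|z|^4}\le\int\frac{|\nabla\eta|^2\,e(u)}{|z|^2}.
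\end{equation}
For large $T$, let $\eta_T=1$ in $B_3$ and $\eta_T=\min\{1,(2-T^{-1}\log\log|z|)^+\}$ outside $B_3$. Splitting into the annuli $\{l<\log|z|<l+1\}$, $l\in\Z$, we get
\[
\int\frac{|\nabla\eta_T|^2\,e(u)}{|z|^2}\le\frac{C}{T^2}\sum_{e^T-1<l<e^{2T}}\frac1l\le\frac CT .
\]
If $u$ is stable, \eqref{six-ineq} gives $W(u)\equiv0$, and hence $DW(u)\equiv0$ because $W\ge0$. Then $\nabla u$ is harmonic with $\int_{B_R}|\nabla u|^2=o(R^6)$, so it vanishes.

If $u$ is stable outside $\overline{B_R}$, take $\eta=\chi\eta_T$, where $\chi$ is smooth, $\chi=0$ in $B_{R+1}$ and $\chi=1$ outside $B_{R+2}$. The right-hand side of \eqref{six-ineq} stays bounded as $T\to\infty$, which proves the last claim.
\end{proof}

\section{Existence, uniqueness and monotonicity of the saddle solution}\label{sec:saddle}
Let $u$ be a saddle solution. Then $u=0$ on $\cone$ by continuity, since $q/|q|$ takes every value in the unit circle near any point of $\cone$. Outside $\cone$ the modulus $f=|u|$ is positive and
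\begin{equation}\label{modulus}
-\Delta f+Vf=f(1-f^2),\qquad V:=|\nabla\arg q|^2=\frac{4\rho}{s^2}.
\end{equation}
In particular, for every Lipschitz $\psi$ with compact support outside $\cone$,
\begin{equation}\label{picone}
\int|\nabla\psi|^2+(V-1+f^2)\psi^2=\int f^2|\nabla(\psi/f)|^2\ge0 .
\end{equation}

We use two standard facts. A closed subset of $\R^{2m}$ with locally finite $\mathcal H^{2m-2}$ measure has zero $H^1$ capacity \cite[Section 4.7]{EG}, and such a set is removable for bounded harmonic functions \cite[Section 5.2]{AG}. They apply to $\cone$. For $m\ge3$ they also apply to
\[
\Sigma=\cone\cup\{\tau=0\},
\]
because the algebraic set $\{\tau=0\}$ has dimension $m+1$.

We also need the barrier
\[
f_0=\frac{s}{\sqrt S},\qquad S=s^2+16\rho+32(m+2).
\]

\begin{lemma}\label{MP}
Let $f$ be the modulus of a saddle solution and let $K\supset\cone$ be a closed set of zero capacity. Let $h$ be locally Lipschitz outside $K$, with $0\le h\le C(1+|z|)$ and
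\[
-\Delta h+(V-1+f^2+f_0^2)h\le0\qquad\text{weakly in }\R^{2m}\setminus K .
\]
Then $h\equiv0$.
\end{lemma}

\begin{proof}
Where $V\le2$ we have $s^2\ge2\rho\ge2s$, and therefore $f_0^{-2}\le8m+25$. Hence
\[
1\le(V-1)+C_0f_0^2\quad\text{outside }\cone,\qquad C_0=2(8m+25).
\]
The form $\mathcal B(\psi)=\int|\nabla\psi|^2+(V-1+f^2+f_0^2)\psi^2$ dominates $\int(V-1)\psi^2$ and, by \eqref{picone}, also $\int f_0^2\psi^2$. Testing the inequality for $h$ with $\eta^2h$, we obtain
\[
\int\eta^2h^2\le(1+C_0)\mathcal B(\eta h)\le(1+C_0)\int|\nabla\eta|^2h^2
\]
for every Lipschitz $\eta$ with compact support outside $K$. As $K$ has zero capacity and $h$ is bounded on bounded sets, the inequality between the outer terms holds for every Lipschitz $\eta$ with compact support. By the growth of $h$ it holds for $\eta=e^{-\epsilon|z|}$ as well. Taking $\epsilon^2(1+C_0)<1$ gives $h\equiv0$.
\end{proof}

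\begin{proposition}\label{existence}
For $m\ge2$ there is exactly one saddle solution $u$. Its modulus depends only on $(s,\tau)$ and satisfies $f_0\le f\le1$.
\end{proposition}

\begin{proof}
We compute $\Delta S=16\rho+64m$ and $2\nabla q\cdot\nabla S=(16\rho+128)q$. Thus $u_0=qS^{-1/2}$ satisfies
\[
-\Delta u_0=\Big(\frac{16\rho+32(m+2)}{S}-\frac{3|\nabla S|^2}{4S^2}\Big)u_0
=\Big(1-f_0^2-\frac{3|\nabla S|^2}{4S^2}\Big)u_0 .
\]
So $f_0$ is a subsolution of \eqref{modulus}, while $1$ is a supersolution. In $\Omega_l=\{|z|<l,\ s>1/l\}$ we start from $f^{(0)}=1$ and solve
\[
(-\Delta+V+2)f^{(i+1)}=3f^{(i)}-(f^{(i)})^3,\qquad f^{(i+1)}-1\in H^1_0(\Omega_l).
\]
The iterates decrease and stay above $f_0$. By uniqueness for the linear problem, they are unchanged by the maps $z\mapsto e^{it}Az$, $A\in O(m)$. Let $i\to\infty$, and then $l\to\infty$ along a subsequence. We obtain a solution $f=f(s,\tau)$ of \eqref{modulus} outside $\cone$, with $f_0\le f\le1$.

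The function $\arg q$ is harmonic, and by Lemma \ref{reduction} its gradient is orthogonal to $\nabla f$. Therefore $u=fq/|q|$ solves \eqref{GL} outside $\cone$. Both $u$ and $\Delta u$ are bounded there. Subtracting a local Newtonian potential, we see that $\cone$ is removable, so $u$ is a saddle solution.

If $\tilde f$ is the modulus of any saddle solution, then $d=f-\tilde f$ solves
\[
-\Delta d+(V-1+f^2+f\tilde f+\tilde f^2)d=0
\]
outside $\cone$, and $f^2+f\tilde f\ge f_0^2$. By Kato's inequality, Lemma \ref{MP} applies to $\tilde f$ and $h=|d|$. Hence $\tilde f=f$.
\end{proof}

From now on $u$ is the saddle solution and $f=|u|$. Note that $|\nabla f|\le|\nabla u|\le C$.

\begin{lemma}\label{growth}
For $R\ge2$ one has $\int_{B_R}e(u)\le CR^{2m-2}\log R$. Moreover $\int_{\partial B_R}W(u)\ge cR^{2m-3}$ for some $c>0$ and all large $R$.
\end{lemma}

\begin{proof}
On $\cone\cap\partial B_1$ the gradients of $\xi_1$ and $\xi_2$ are independent and tangent to the sphere. Hence, for $0<\delta\le1$, the set $\{|q|\le\delta\}\cap\partial B_1$ has measure comparable to $\delta^2$. For the same reason and by homogeneity, $\dist(z,\cone)\le C|q(z)|/|z|$.

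Write $z=r\omega$ with $|\omega|=1$ and $r\ge1$. From $f\ge f_0$ we get $1-|u|^2\le C/(1+r^2|q(\omega)|^2)$, and so
\[
\int_{B_{2R}}(1-|u|^2)\le CR^{2m-2}\log R .
\]
This bounds the integral of $W(u)$. It also bounds that of $|\nabla u|^2$, as one sees by multiplying
\[
|\nabla u|^2=|u|^2(1-|u|^2)-\tfrac12\Delta(1-|u|^2)
\]
by a smooth cut-off function and integrating by parts twice. Finally $|u(r\omega)|\le Cr|q(\omega)|$, so $|u|\le1/2$ on a fraction at least $cR^{-2}$ of $\partial B_R$.
\end{proof}

On the quadrant $\mathcal Q=\{s>0,\ \tau>0\}$, equation \eqref{modulus} becomes
\begin{equation}\label{reduced}
-\mathcal Af+\frac{f}{s^2}=F:=\frac{f(1-f^2)}{4\rho}\ge0,\qquad
\mathcal A=\partial_s^2+\frac1s\partial_s+\partial_\tau^2+\frac{m-2}{\tau}\partial_\tau .
\end{equation}
We shall also use the coordinates $r_1>r_2>0$ given by $\tau+is=(r_1+ir_2)^2$, that is,
\[
s=2r_1r_2,\qquad\tau=r_1^2-r_2^2,\qquad\rho=r_1^2+r_2^2,\qquad V=r_1^{-2}+r_2^{-2}.
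\]
This change of variables is conformal with Jacobian $4\rho$. Put $\mathfrak m=r_1r_2\tau^{m-2}$. By Lemma \ref{reduction}, on functions of $(r_1,r_2)$ the measure $dz$ is a constant times $\mathfrak m\,dr_1dr_2$, the length of the gradient is the Euclidean one, and the Laplacian of $\R^{2m}$ is $\mathfrak m^{-1}\sum_i\partial_{r_i}(\mathfrak m\,\partial_{r_i})$.

The next lemma parallels the monotonicity properties proved in \cite{CT2,C} for the Allen--Cahn equation.

\begin{lemma}\label{monotone}
Let $m\ge3$. Then in $\mathcal Q$
\[
f_s>0\qquad\text{and}\qquad 0\le-f_\tau\le\frac{r_2}{r_1}\,f_s .
\]
\end{lemma}

\begin{proof}
Let $L=-\Delta+V-1+3f^2$. Suppose that $h$ is smooth outside $\Sigma$, that $|h|\le C(1+|z|)$, and that $Lh\ge0$ wherever $h<0$. Then $h\ge0$, by Kato's inequality and Lemma \ref{MP} applied to $h^-$. We use this three times.

First let $h=z\cdot\nabla f=2(sf_s+\tau f_\tau)$. Since $V$ is homogeneous of degree $-2$, we have $Lh=2f(1-f^2)\ge0$, so $h\ge0$. The complement of $\cone$ is connected and $f\not\equiv1$. The strong maximum principle therefore gives $h>0$ there.

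Next let $h=-f_\tau$. It is bounded, because $|f_\tau|\le|\nabla u|/(2|z|)$ and $\nabla u(0)=0$. Differentiating \eqref{reduced} in $\tau$ gives
\[
Lh=4\rho\Big(\frac{\tau F}{\rho^2}-\frac{m-2}{\tau^2}\,h\Big).
\]
Hence $f_\tau\le0$. It follows that $f_s>0$ and $f_{r_2}=2r_1f_s-2r_2f_\tau>0$.

Finally let $h=f_{r_1}=2r_2f_s+2r_1f_\tau$, which is bounded by $|\nabla u|$. Differentiating \eqref{modulus} in $r_1$ gives
\[
Lh=(\log\mathfrak m)_{r_1r_1}\,h+(\log\mathfrak m)_{r_1r_2}\,f_{r_2}+\frac{2f}{r_1^3}.
\]
Here $(\log\mathfrak m)_{r_1r_1}<0$ and $(\log\mathfrak m)_{r_1r_2}=(m-2)\big[(r_1-r_2)^{-2}-(r_1+r_2)^{-2}\big]>0$. Hence $h\ge0$, which is the last inequality.
\end{proof}

\section{Stability from dimension eight and proof of Theorem \ref{main}}\label{sec:stab}
We begin with the mode that moves the zero set from $\{q=0\}$ to $\{q=\text{const}\}$. In the next proposition and in its proof, integrals are taken over $\mathcal Q$ with respect to $s\tau^{m-2}\,ds\,d\tau$. The symbol $\nabla$ stands for $(\partial_s,\partial_\tau)$, and $\dive$ is the divergence for this measure, so that $\mathcal A=\dive\nabla$.

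\begin{proposition}\label{mode}
Let $m\ge4$. For all real Lipschitz functions $\alpha,\beta$ with compact support in $\mathcal Q$,
\[
I(\alpha,\beta):=\int|\nabla\alpha|^2+|\nabla\beta|^2+\frac{2(\alpha-\beta)^2}{s^2}+\frac{(3f^2-1)\alpha^2+(f^2-1)\beta^2}{4\rho}\ \ge0 .
\]
\end{proposition}

\begin{proof}
We introduce
\[
g=\frac fs,\quad \kappa=\frac{f_s}{g},\quad \sigma=\frac{s^2}{\rho^2},\quad
\lambda=-\frac{f_\tau}{f_s},\quad \mu=\frac{1+\lambda^2}{2},\quad \theta=1-\frac{\lambda\tau}{s}.
\]
Let $t=r_2/r_1<1$, so that $\tau/s=(1-t^2)/(2t)$ and $\sigma=4t^2/(1+t^2)^2$. Lemma \ref{monotone} says that $\kappa>0$ and $0\le\lambda\le t$. Therefore
\begin{equation}\label{range}
\frac12\le\mu\le\frac{1+t^2}{2}\le\theta\le1,\qquad\lambda^4\le t^2\le\sigma\theta^2 .
\end{equation}
Also $(1-\sigma)\lambda^2=\sigma(1-\theta)^2$, that is,
\begin{equation}\label{relation}
(1-\sigma)\mu=\tfrac12-\sigma\theta+\tfrac12\sigma\theta^2 .
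\end{equation}

\emph{Step 1: factorization.} By \eqref{reduced},
\begin{align*}
-\mathcal Af_s+\frac{2}{s^2}(f_s-g)+\frac{3f^2-1}{4\rho}\,f_s&=-\frac{sF}{\rho^2},\\
-\mathcal Ag+\frac{2}{s^2}(g-f_s)+\frac{f^2-1}{4\rho}\,g&=0 .
\end{align*}
As for the planar vortex in \cite{DFK}, we write $\alpha=\eta f_s$ and $\beta=\zeta g$. Testing the two equations with $\eta^2f_s$ and $\zeta^2g$, we obtain
\begin{equation}\label{step1}
I=\int f_s^2|\nabla\eta|^2-\frac{sFf_s}{\rho^2}\,\eta^2+g^2|\nabla\zeta|^2+\frac{g^2}{\rho^2}\,\frac{2\kappa}{\sigma}(\eta-\zeta)^2 .
\end{equation}

\emph{Step 2: the terms in $\eta$.} Let $X=\rho^{-2}(\frac32s,\tau)$ and $n=\theta+\frac12\ge1$. Then $X\cdot\nabla f=n\,sf_s/\rho^2$. Since $F\ge0$, equation \eqref{reduced} gives
\[
-\frac{sFf_s}{\rho^2}\ge-F\,X\cdot\nabla f=(X\cdot\nabla f)\,\mathcal Af-\frac{g^2}{\rho^2}\,n\kappa .
\]
Integrating by parts as in the Pohozaev identity,
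\begin{multline*}
\int\eta^2(X\cdot\nabla f)\mathcal Af=\int\eta^2\Big(\tfrac12|\nabla f|^2\dive X-DX[\nabla f,\nabla f]\Big)\\
+\int\eta\,\nabla\eta\cdot\Big(|\nabla f|^2X-2(X\cdot\nabla f)\nabla f\Big).
\end{multline*}
The vector in the last bracket has length $|\nabla f|^2|X|=2\mu f_s^2|X|$. So the last integrand is at least $-f_s^2|\nabla\eta|^2-\mu^2f_s^2|X|^2\eta^2$. Moreover
\begin{gather*}
\rho^2\dive X=m-\sigma,\qquad\rho^2|X|^2=1+\tfrac54\sigma,\\
\rho^2DX[\nabla f,\nabla f]=\big(\tfrac32+\lambda^2-2\sigma\theta n\big)f_s^2 .
\end{gather*}
Altogether
\begin{equation}\label{step2}
\int f_s^2|\nabla\eta|^2-\frac{sFf_s}{\rho^2}\,\eta^2\ge\int\frac{g^2}{\rho^2}\,(\Gamma\kappa^2-n\kappa)\,\eta^2 ,
\end{equation}
where, by \eqref{relation},
\begin{align*}
\Gamma&=\mu(m-\sigma)-\tfrac32-\lambda^2+2\sigma\theta n-\mu^2\big(1+\tfrac54\sigma\big)\\
&=(m-4)\mu+\tfrac14(1-\lambda^4)+\tfrac52\sigma\theta^2-\tfrac54\sigma\mu^2 .
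\end{align*}
As $m\ge4$, \eqref{range} shows that $\Gamma\ge\frac14+\sigma\theta^2$.

\emph{Step 3: the term in $\zeta$.} Let $Y=\rho^{-2}(\frac7{10}s,\frac45\tau)$ and $p=\frac85\theta-\frac15$. Then
\begin{gather*}
\rho^2\dive Y=\tfrac75+\tfrac45(m-3)+\tfrac15\sigma,\qquad
\rho^2|Y|^2=\tfrac{16}{25}-\tfrac3{20}\sigma,\\
\rho^2\,Y\cdot\nabla\log g^2=p\kappa-\tfrac75 .
\end{gather*}
Expanding $\int g^2|\nabla\zeta+\zeta Y|^2\ge0$ and using $m\ge4$ again, we get
\begin{equation}\label{step3}
\int g^2|\nabla\zeta|^2\ge\int\big(\dive(g^2Y)-g^2|Y|^2\big)\zeta^2
\ge\int\frac{g^2}{\rho^2}\Big(\frac4{25}+\frac\sigma4+p\kappa\Big)\zeta^2 .
\end{equation}

\emph{Step 4: a pointwise inequality.} Let $\gamma=\frac15+\frac12\sigma\theta$. By the Cauchy--Schwarz inequality $(\frac14+\sigma\theta^2)(\frac4{25}+\frac\sigma4)\ge\gamma^2$, so
\[
\Gamma\kappa^2\eta^2+\Big(\frac4{25}+\frac\sigma4\Big)\zeta^2\ge2\gamma\kappa\,\eta\zeta .
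\]
Combining this with \eqref{step1}, \eqref{step2} and \eqref{step3} gives
\[
I\ge\int\frac{\kappa g^2}{s^2}\Big[(2-\sigma n)\eta^2-2(2-\sigma\gamma)\eta\zeta+(2+\sigma p)\zeta^2\Big].
\]
The diagonal coefficients of the form in brackets are positive, and its determinant is $\sigma\mathcal E$, where
\[
\mathcal E(\sigma,\theta)=\tfrac35(2\theta-1)+\sigma\Big(2\theta-\big(\theta+\tfrac12\big)\big(\tfrac85\theta-\tfrac15\big)-\big(\tfrac15+\tfrac12\sigma\theta\big)^2\Big).
\]
On $[0,1]\times[\frac12,1]$ this function is concave in each variable separately. Its values at the corners are
\[
\mathcal E(0,\tfrac12)=0,\qquad\mathcal E(0,1)=\tfrac35,\qquad\mathcal E(1,\tfrac12)=\tfrac{79}{400},\qquad\mathcal E(1,1)=\tfrac1{100}.
\]
Hence $\mathcal E\ge0$ on the whole rectangle, and $I\ge0$.
\end{proof}

We now pass to arbitrary perturbations.

\begin{proposition}\label{stable}
If $m\ge4$, then the saddle solution is stable.
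\end{proposition}

\begin{proof}
For \eqref{GL} the second variation is
\[
Q(\phi)=\int_{\R^{2m}}|\nabla\phi|^2+(2f^2-1)|\phi|^2+\re(\bar u^2\phi^2)\,dz .
\]
It is continuous on $H^1$, and $\Sigma$ has zero capacity. So we may assume that $\phi\in C_c^\infty(\R^{2m}\setminus\Sigma;\C)$.

\emph{Step 1: restriction to planes.} Let $e_1,\dots,e_m$ be the standard basis of $\R^m$ and let $\varepsilon=(e_1+ie_2)/\sqrt2$. For $A\in SO(m)$ and $w=(r_1e^{i\varphi_1},r_2e^{i\varphi_2})\in\C^2$ with $r_1>r_2>0$, set
\[
\Psi(A,w)=A(w_1\varepsilon+w_2\bar\varepsilon),\qquad\tilde\phi=\phi\circ\Psi .
\]
The map $w\mapsto\Psi(A,w)$ is an isometry and $q\circ\Psi=2w_1w_2$. Thus $r_1,r_2$ are the coordinates of Section \ref{sec:saddle}, and $u\circ\Psi=fe^{i(\varphi_1+\varphi_2)}$. Average over $SO(m)$ and apply \eqref{measure} both in $\R^{2m}$ and in $\R^4$. For every integrable $h$ this gives
\begin{equation}\label{planes}
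\int_{\R^{2m}}h\,dz=c\int_{SO(m)}\int_{\{r_1>r_2\}}h\circ\Psi\ \tau^{m-2}\,dw\,dA,
\end{equation}
where $c>0$ and $dA$ is the Haar measure.

For $3\le j\le m$, let $X_j$ and $Y_j$ be the left-invariant vector fields on $SO(m)$ that generate the rotations of $e_1$ towards $e_j$ and of $e_2$ towards $e_j$, respectively. Write $w_1\varepsilon+w_2\bar\varepsilon=b_1e_1+b_2e_2$. Then $X_j\Psi=b_1Ae_j$ and $Y_j\Psi=b_2Ae_j$. For every $\nu\in\C$,
\[
(\re\bar\nu b_1)^2+(\re\bar\nu b_2)^2=\tfrac12\big(|\nu|^2\rho+\re(\bar\nu^2q)\big)\le\tfrac12(r_1+r_2)^2|\nu|^2\le2r_1^2|\nu|^2 .
\]
We apply this to the components along $\C Ae_j$ of the gradients of $\re\phi$ and $\operatorname{Im}\phi$, and obtain
\begin{equation}\label{gradient}
|\nabla\phi|^2\circ\Psi\ge|\nabla_w\tilde\phi|^2+\frac1{2r_1^2}\sum_{j=3}^m\big(|X_j\tilde\phi|^2+|Y_j\tilde\phi|^2\big).
\end{equation}

\emph{Step 2: Fourier modes.} Expand
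\[
\tilde\phi=\sum_{k\in\Z^2}\phi_k(A,r_1,r_2)\,e^{i(k_1+1)\varphi_1+i(k_2+1)\varphi_2}.
\]
Let $R_t$ be the rotation by the angle $t$ in the plane of $e_1,e_2$, and let $Z$ be the corresponding left-invariant field. Since $\Psi(AR_t,w)=\Psi(A,(e^{-it}w_1,e^{it}w_2))$, we have $Z\phi_k=i(k_2-k_1)\phi_k$. The fields $X_j,Y_j$ are skew-adjoint in $L^2(SO(m))$ and $[X_j,Y_j]=\pm Z$. Hence, in that space,
\[
|k_1-k_2|\,\|\phi_k\|^2=\big|\langle[X_j,Y_j]\phi_k,\phi_k\rangle\big|\le\|X_j\phi_k\|^2+\|Y_j\phi_k\|^2 .
\]
There are $m-2\ge2$ values of $j$, and we put
\[
V_k=\frac{(k_1+1)^2+|k_1-k_2|}{r_1^2}+\frac{(k_2+1)^2}{r_2^2}.
\]
The mean of $\re(\bar u^2\phi^2)\circ\Psi$ over $(\varphi_1,\varphi_2)$ is $f^2\sum_k\re(\phi_k\phi_{-k})$. So the modes $k$ and $-k$ are coupled, as in the planar case \cite{M}. From \eqref{planes}, \eqref{gradient} and $|\nabla|\phi_k||\le|\nabla\phi_k|$ we conclude that
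\[
Q(\phi)\ge c'\int_{SO(m)}\sum_{k\in\Z^2}J_k(|\phi_k|,|\phi_{-k}|)\,dA,\qquad c'>0,
\]
where, with gradients taken in $(r_1,r_2)$,
\begin{multline*}
J_k(a,b)=\int_{\{r_1>r_2>0\}}\Big[|\nabla a|^2+|\nabla b|^2+V_ka^2+V_{-k}b^2\\
+(f^2-1)(a^2+b^2)+f^2(a-b)^2\Big]\mathfrak m\,dr_1dr_2 .
\end{multline*}

\emph{Step 3: each mode is nonnegative.} Let $a,b\ge0$ be Lipschitz with compact support in $\{r_1>r_2>0\}$.

If $k_2=0$, then $V_k\ge V$ and $V_{-k}\ge V$, since $(l+1)^2+|l|\ge1$ for every integer $l$. So $J_k(a,b)\ge0$ by \eqref{picone}.

If $k_2\ne0$, then $k_1^2+|k_1-k_2|\ge1$, and therefore
\[
V_k+V_{-k}=\frac{2(1+k_1^2+|k_1-k_2|)}{r_1^2}+\frac{2(1+k_2^2)}{r_2^2}\ge4V .
\]
Set $\alpha=|a-b|/\sqrt2$ and $\beta=(a+b)/\sqrt2$. Then $\alpha^2+\beta^2=a^2+b^2$ and $|\nabla\alpha|^2+|\nabla\beta|^2=|\nabla a|^2+|\nabla b|^2$ almost everywhere, while
\[
V_ka^2+V_{-k}b^2\ge4V\min\{a,b\}^2=2V(\alpha-\beta)^2 .
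\]
Thus the bracket in $J_k(a,b)$ is at least
\[
|\nabla\alpha|^2+|\nabla\beta|^2+2V(\alpha-\beta)^2+(3f^2-1)\alpha^2+(f^2-1)\beta^2 .
\]
Changing variables to $(s,\tau)$, we get $J_k(a,b)\ge\frac12I(\alpha,\beta)$, which is nonnegative by Proposition \ref{mode}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence, uniqueness and invariance are in Proposition \ref{existence}, and the zero set was identified at the start of Section \ref{sec:saddle}. For $m=2$, Lemma \ref{growth} shows that the growth assumption of Theorem \ref{four} holds. As $u$ is not constant, it is unstable. For $m=3$, Lemma \ref{growth} gives the growth assumption of Theorem \ref{six} together with $\int W(u)|z|^{-4}=\infty$. So $u$ is unstable outside every ball, and there are infinitely many test functions with disjoint supports on which $Q$ is negative. Part (iii) is Proposition \ref{stable}.
\end{proof}

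\end{document}
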